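# The Bateman–Horn conjecture over 𝔽_q[T] for every sufficiently large q

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bateman–Horn conjecture over $\mathbb F_q[T]$, with a power saving, for every separable system of polynomials. The field is fixed, has arbitrary characteristic, and is large only in terms of the total degree of the system. This includes the Hardy–Littlewood prime tuples conjecture. We also prove Chowla's conjecture over these fields, and the Conrad–Conrad–Gross conjecture for purely inseparable polynomials.

## 1. Results

Let $q$ be a power of a prime $p$, and let $\mathcal M_n$ be the set of monic polynomials of degree $n$ in $\mathbb F_q[T]$. The letter $P$ denotes a monic prime, and $|P|=q^{\deg P}$. The von Mangoldt function $\Lambda$ and the Möbius function $\mu$ ignore leading coefficients.

Let $F_1,\dots,F_r\in\mathbb F_q[T,X]$ have degrees $d_i\ge1$ in $X$. Put $F=\prod F_i$ and $d=\sum d_i$, and write $F_i(f)=F_i(T,f(T))$. Let $\nu(P)$ be the number of roots of $F$ modulo $P$, and set
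$$\mathfrak S=\prod_P\Big(1-\frac{\nu(P)}{|P|}\Big)\Big(1-\frac1{|P|}\Big)^{-r},$$
with the primes ordered by degree. Finally, put
$$q_0(d)=(d+4)^{480d^3},\qquad \delta=\frac1{50d^2}.$$
Throughout, $n$ is large, and implied constants depend only on $q$ and the $F_i$.

**Theorem A.** *Suppose that $F$ is separable in $X$ and $q\ge q_0(d)$.*

*(i) If every $F_i$ is irreducible in $\mathbb F_q[T,X]$, then $\mathfrak S>0$ and*
$$\sum_{f\in\mathcal M_n}\prod_{i=1}^r\Lambda(F_i(f))=\mathfrak S\,q^n+O(q^{(1-\delta)n}).$$
*The number of $f\in\mathcal M_n$ for which all $F_i(f)$ are irreducible is asymptotic to $\mathfrak S q^n/(d_1\cdots d_r\,n^r)$.*

*(ii) With no irreducibility assumption,*
$$\sum_{f\in\mathcal M_n}\prod_{i=1}^r\mu(F_i(f))=O(q^{(1-\delta)n}).$$
*This remains true if some, but not all, of the factors $\mu$ are replaced by $\Lambda$.*

For inseparable $F$, the formula in (i) can fail. Conrad, Conrad and Gross [CCG, §§4–5] found the reason. If $F$ is irreducible and is a polynomial in $X^p$ (in $X^4$ when $p=2$), then there is a monic $\Delta\in\mathbb F_q[T]$ such that, for large $n$ and $f\in\mathcal M_n$,
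$$\mu(F(f))\ \text{ depends only on $n$ and on } f \bmod \Delta. \tag{1}$$
Let $\mathfrak b_n$ be the mean of $\mu(F(f))$ over those $f\in\mathcal M_n$ with $F(f)$ coprime to $\Delta$. They conjectured that the correct main term has the extra factor $1-\mathfrak b_n$ [CCG, Conjecture 6.2].

**Theorem B.** *Let $r=1$ and $F=aX^d+b$, where $d>1$ is a power of $p$, and $a,b\in\mathbb F_q[T]$ are coprime with $ab'-a'b\ne0$. Let $q\ge q_0(d)$.*

*(i) If $d=2$, both displayed estimates of Theorem A hold.*

*(ii) If $d>2$, take $\Delta$ in (1) to be divisible by $ab'-a'b$. Then*
$$\sum_{f\in\mathcal M_n}\Lambda(F(f))=(1-\mathfrak b_n)\,\mathfrak S\,q^n+O(q^{(1-\delta)n}).$$

Non-monic $f$ are covered by rescaling $X$.

### Previous results

For fixed $q$, the best results known to me all require $p$ to be odd.

* Sawin and Shusterman [SS1] proved the prime-pair asymptotic for $q>685090p^2$, and Chowla's conjecture for $r$ shifts when $q>e^2r^2p^2$.
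* In [SS2] they proved Bateman–Horn for one monic quadratic when $q>2^{10}3^2e^2p^4$. They also proved cancellation in $\sum\mu(F(f))$ for separable $F$ when $q>4e^2d^2p^2$.
* Gou, Wang and Xu [GWX] recently obtained the prime-pair and Goldbach asymptotics for all odd $q>10^{200}$, through two-point Möbius correlations.

Entin [E] treated the different limit $q\to\infty$ with $n$ fixed. Pollack [Pol] constructed sparse infinite families of prime values for certain systems with constant coefficients.

To my knowledge, no fixed-$q$ asymptotic was known for any system with $d\ge3$, such as a prime triple or a cubic. None was known for $d\ge2$ in characteristic $2$, or for an inseparable polynomial with nonzero main term. Theorem A(ii) also removes the dependence on $p$ from [SS1, SS2], so it applies to large prime fields.

In the cases they cover, those papers have better thresholds and uniformity in the coefficients, which we do not pursue. We do not treat small fields or general inseparable polynomials.

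### Method

Sawin [S1] evaluates wild Kloosterman sums modulo $\pi^n$ by translating the variable through the largest subgroup on which the awkward factors are constant and the phase is additive. Frobenius makes this subgroup unexpectedly large, and only the cosets carrying a trivial character contribute.

In Lemma 5 we apply this idea to cohomology. The role of $\pi$ is played by the equation $\epsilon$ of the hyperplane at infinity in the space of polynomials $f$. Sums over residue discs become nearby cycles.

As $\epsilon\to0$, the roots of $F(f)$ form clusters, some too wildly ramified to compute with. Translations that move one cluster and freeze the others make that computation unnecessary (Lemma 3). In the inseparable case there are too few such translations, and we use Sawin's argument: at the critical radius the equation becomes additive, and all nontrivial characters drop out (Lemma 5). No estimate from [S1] is needed.

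The other main ingredient is a Lefschetz theorem for special linear sections, in the spirit of [GM]. It lets us look only at points where many clusters force cancellation. For earlier uses of vanishing cycles and local product decompositions in this subject, see [S2, SS1, SS2].

## 2. Standard tools

Cohomology is étale cohomology over $\overline{\mathbb F}_q$. We fix an odd prime $\ell\ne p$ and omit Tate twists. We use the following facts.

* **Artin vanishing** (SGA 4, XIV). A constructible sheaf on an affine variety has no cohomology above the dimension of its support.
* **Duality.** Verdier duality over a field commutes with external tensor products and finite pushforward. Up to a shift, it commutes with smooth pullback.
* **Nearby cycles.** Over a henselian trait, $R\Psi$ commutes with smooth pullback. In particular, the Milnor fibres of a smooth morphism are connected. Gabber's Künneth formula [I, Théorème 4.7] states that $R\Psi(K_1\boxtimes K_2)=R\Psi K_1\boxtimes R\Psi K_2$ for bounded constructible $\mathbb F_\ell$-complexes on schemes of finite type over the trait. It requires no tameness.
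* **Weights** [D]. For a local system with finite monodromy, the Frobenius eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$.
* **Betti numbers** [K, Theorem 12]. If $V\subset\mathbb A^s$ is defined by $k$ equations of degree at most $e$, then $\sum_i\dim H^i_c(V,\mathbb Q_\ell)\le3(e+2)^{s+k}$.

## 3. The key estimate and its geometry

For nonzero $Q\in\mathbb F_q[T]$, put
$$\mu_j(Q)=\sum_{D\in\mathcal M_j,\ D\mid Q}\mu(D).$$
Then
$$\Lambda(Q)=-\sum_j j\,\mu_j(Q),\qquad \mu(Q)=\mu_{\deg Q}(Q). \tag{2}$$

For large $n$, the degree $N_i=d_in+O(1)$ and the leading coefficient of $F_i(f)$ do not depend on $f\in\mathcal M_n$. Put $N=\sum N_i$. For $\mathbf j=(j_i)$ with $0\le j_i\le N_i$, write $|\mathbf j|=\sum j_i$ and
$$S(\mathbf j)=\sum_{f\in\mathcal M_n}\prod_i\mu_{j_i}(F_i(f)).$$

**Proposition 1.** *Let $q\ge q_0(d)$. Then $S(\mathbf j)\ll q^{\,n-n/(48d^2)}$ in each of the following cases.*

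* *Separable case: $F$ is separable in $X$, and $j_i\ge d_in/d$ for some $i$.*
* *Wild case: $r=1$ and $F=aX^d+b$, where $d>1$ is a power of $p$ and $(b/a)'\neq0$. Moreover $j\ge n/2$, and if $d>2$ then also $N-j\ge n/2$.*

The proof occupies Sections 3–7.

**Compactification.** Write $F_i(T,T^n+X)=\sum_lA_{i,l}X^l$. View $A_{i,l}$ as a binary form of degree $N_i-l(n-1)$. For a scalar $\epsilon$ and a binary form $g$ of degree $n-1$, put
$$\Phi_i(\epsilon,g)=\sum_lA_{i,l}\,\epsilon^{d_i-l}g^l .$$
This is a form of degree $N_i$. For $\epsilon\ne0$ it represents $\epsilon^{d_i}F_i(T^n+g/\epsilon)$. For $\epsilon=0$ it equals $A_ig^{d_i}$, where $A_i=A_{i,d_i}$ has degree $O(1)$. So it is nonzero at every point $[\epsilon:g]\in\mathbb P^n$. Put $\Phi=\prod\Phi_i$ and $A=\prod A_i$.

Define
$$\overline Y\subset\mathbb P^n\times\prod_i\big(\mathbb P^{j_i}\times\mathbb P^{N_i-j_i}\big)$$
by the equations $[D_iE_i]=[\Phi_i(\epsilon,g)]$, where $D_i$ and $E_i$ are forms of degrees $j_i$ and $N_i-j_i$. The projection $\rho:\overline Y\to\mathbb P^n$ is finite.

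Let $Y\subset\overline Y$ be the open set where $\epsilon\ne0$ and every $D_i$ is squarefree. Let $\mathcal S$ be the rank-one local system on $Y$ given by the product of the signs of the permutations of the roots of the $D_i$. Its Frobenius trace is $(-1)^{|\mathbf j|}\prod\mu(D_i)$. With $\mathbb Q_\ell$-coefficients, the trace formula and the weight bound give
$$|S(\mathbf j)|\le\sum_iq^{i/2}\dim H^i_c(Y,\mathcal S). \tag{3}$$

In Sections 3–6 we use $\mathbb F_\ell$-coefficients. Let $\mathcal F$ be the extension of $\mathcal S$ by zero to $\overline Y$.

**Lemma 2.** *Let $L\subset\mathbb P^n$ be any linear subspace of dimension $h$. Let $Z\subset\rho^{-1}(L)$ be cut out by $c$ further equations. Suppose each equation is linear in a single form $D_i$ or $E_i$ whose degree is at least $d_ih+\deg A_i$. Then*
$$H^k(\overline Y\setminus Z,\mathcal F)=0\qquad\text{for }k\ge2n-h+c.$$

*Proof.* Consider a fibre of the projection from $\overline Y$ to the projective space of one of these forms. At points of the fibre with $\epsilon=0$, the given form divides $A_ig^{d_i}$. This forces $g$ to be divisible by a fixed form of degree at least $h$. So the image of the fibre in $\mathbb P^n$ meets $\{\epsilon=0\}$ in dimension at most $n-1-h$. Hence the fibre has dimension at most $n-h$.

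Cover $\overline Y\setminus Z$ by the nonvanishing loci of the $n-h$ equations of $L$ and of the $c$ further equations. An intersection involving a set of the first kind is affine, because $\rho$ is finite. It has no cohomology above degree $n$.

Any other intersection has a proper map $\sigma$ to an affine variety, with fibres of dimension at most $n-h$. The sheaf $R^s\sigma_*\mathcal F$ vanishes for $s>2(n-h)$, and its support has dimension at most $n-s/2$. By Artin vanishing, such an intersection has no cohomology above degree $2n-h$.

In the Čech spectral sequence, the two kinds of intersection occur in Čech degrees at most $n-h+c-1$ and $c-1$ respectively. The lemma follows. ∎

## 4. Clusters at infinity

Fix $x\in\overline Y$ above a point $[0:g_0]$. Choose an affine coordinate $t$ on $\mathbb P^1$ such that $Ag_0$ does not vanish at $t=\infty$, and regard all forms as polynomials in $t$. Thus $g$ ranges over all polynomials of degree less than $n$.

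Let $B$ be the henselization of $\mathbb A^{n+1}=\{(\epsilon,g)\}$ at $(0,g_0)$. Let $\mathbb D$ be the henselization of the $\epsilon$-line at $0$, with generic point $\eta$ and separable closure $\bar\eta$. The Milnor fibre $\Omega=B\times_{\mathbb D}\bar\eta$ is normal and irreducible.

Put $e_y=\operatorname{ord}_yg_0$. By Hensel's lemma, over $B$ we have
$$\Phi_i=\text{unit}\cdot\prod_yW_{i,y},$$
where $y$ runs over the zeros of $Ag_0$, and $W_{i,y}$ is monic and reduces to a power of $t-y$. The *cluster* $W_y=\prod_iW_{i,y}$ has degree
$$w_y=de_y+\operatorname{ord}_yA.$$

Let $j_{i,y}$ be the multiplicity of $y$ in the form $D_i$ belonging to $x$. Consider the finite $B_\eta$-scheme parametrizing monic factors of the $W_{i,y}$ of degrees $j_{i,y}$. Take its sign sheaf, extended by zero where a factor is not squarefree, and call the pushforward $\mathcal G_y$. This sheaf depends only on the polynomials $W_{i,y}$ and the integers $j_{i,y}$. Where $W_y$ is squarefree, its stalk is
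$$\bigotimes_i\wedge^{j_{i,y}}\,\mathbb F_\ell[\text{roots of }W_{i,y}]. \tag{4}$$

The component of $\overline Y\times_{\mathbb P^n}B$ through $x$ is the fibre product of the schemes of factors. Its contribution to $\rho_*\mathcal F$ is therefore the extension by zero of $\mathcal G=\bigotimes_y\mathcal G_y$.

For a constructible sheaf $\mathcal E$ on $B_\eta$, define
$$\mathcal N(\mathcal E)=R\operatorname{Hom}_\Omega(\mathcal E,\mathbb F_\ell).$$
This is the stalk of the nearby cycles of $R\mathcal Hom(\mathcal E,\mathbb F_\ell)$, and it lies in degrees $\ge0$. If $K$ is the Verdier dual of $\mathcal F$, then
$$K_x[-2n]=R\operatorname{Hom}_{B_\eta}(\mathcal G,\mathbb F_\ell)=R\Gamma\big(\operatorname{Gal}(\bar\eta/\eta),\mathcal N(\mathcal G)\big). \tag{5}$$

A map from $\mathcal G_y$ to the constant sheaf on $\Omega$ is determined by its generic stalk. Since $\ell$ is odd, we obtain the following criterion.

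> **(∗)** Suppose $W_y$ is generically separable, and each standard basis vector of (4) is negated by some element of the Galois group of $W_y$ over the function field of $\Omega$. Then $\mathcal N(\mathcal G_y)$ lies in degrees $\ge1$.

We call a point $y\in\mathbb P^1$ *good* if $A(y)\ne0$ and the following holds.

* In the separable case, $\prod_i\sum_lA_{i,l}(y)X^l$ has $d$ distinct roots.
* In the wild case, where $\Phi=A\cdot(g^d+\epsilon^d\beta)$ with $\beta$ rational, we have $\beta'(y)\ne0$.

Neither condition depends on the coordinate: in the wild case, changing the dehomogenization multiplies $\beta$ by a $d$-th power. The other points are *bad*, and there are finitely many of them.

Let $\Sigma$ be the set of zeros of $Ag_0$ other than the good simple zeros of $g_0$. Put $\mathcal G_\Sigma=\bigotimes_{y\in\Sigma}\mathcal G_y$.

**Lemma 3.** *If $\sum_{y\in\Sigma}w_y\le n$, then $\mathcal N(\mathcal G_\Sigma)\cong\bigotimes_{y\in\Sigma}\mathcal N(\mathcal G_y)$.*

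*Proof.* Let $\mathcal H_y$ parametrize tuples $(\epsilon,(W_{i,y})_i,\gamma)$ such that the $W_{i,y}$ are monic of the given degrees, $\gamma$ is a polynomial of degree less than $w_y$, and $W_{i,y}\mid\Phi_i(\epsilon,\gamma)$.

Let $B_\Sigma$ parametrize tuples $(\epsilon,g,(W_{i,y})_{i,\,y\in\Sigma})$ such that $W_{i,y}\mid\Phi_i(\epsilon,g)$ and the $W_y$ are pairwise coprime. At our base point, each $W_{i,y}$ is coprime to its cofactor in $\Phi_i$. So $B_\Sigma\to\mathbb A^{n+1}$ is étale there, and the henselization of $B_\Sigma$ is $B$.

Reducing $g$ modulo each $W_y$ gives a map from $B_\Sigma$ to the fibre product of the $\mathcal H_y$ over the $\epsilon$-line. By the Chinese remainder theorem, this is an affine space bundle of rank $n-\sum w_y$ over the open set where the $W_y$ are pairwise coprime. In particular it is smooth.

The same argument for a single $y$ shows that $B\to\mathcal H_y$ is essentially smooth. Hence $\mathcal H_y$ is smooth over the $\epsilon$-line at the base point.

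The sheaf $\mathcal G_y$ is pulled back from $\mathcal H_y$. So $\mathcal G_\Sigma$ is a smooth pullback of an external tensor product. The lemma now follows from the compatibility of duality and of nearby cycles with smooth pullback and with external products. ∎

**Lemma 4.** *In the separable case, let $y$ be good.*

*(a) If $e_y=1$, then $\mathcal G_y$ is constant.*

*(b) If $j_{i,y}>d_i$ for some $i$, then $\mathcal N(\mathcal G_y)$ lies in degrees $\ge1$.*

*Proof.* Near $t=y$ we have
$$\Phi=A\prod_{k=1}^d\big(g-\epsilon\xi_k(t)\big),$$
where the $\xi_k$ are algebraic power series with distinct values at $y$. Accordingly $W_y=\prod_k P_k$, with each $P_k$ monic of degree $e=e_y$. Each $W_{i,y}$ is a product of $d_i$ of the $P_k$. The $P_k$ are pairwise coprime where $\epsilon\ne0$. This proves (a).

In (b) we have $e\ge2$. We show that the Galois group of $W_y$ over $\Omega$ is $(S_e)^d$.

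Write $g_0=(t-y)^eu$. At the base point, a variation $\dot g$ of $g$ changes $P_k$ by $u^{-1}\dot g\bmod(t-y)^e$. So the map $(\epsilon,P_k)$ from $B$ to $\mathbb A^1\times\mathbb A^e$ is essentially smooth. The scheme of ordered roots of $P_k$ is therefore strictly local and essentially smooth over $\mathbb D$. Its Milnor fibre is irreducible, so $P_k$ has Galois group $S_e$ over $\Omega$. By the same smoothness, the discriminant of $P_k$ cuts out a nonempty divisor in $\Omega$.

For $\epsilon\ne0$, a triple root of $W_y$ at a given point imposes three independent linear conditions on $g$. Double roots at two given points impose four. Letting the points vary, both events have codimension at least two.

Thus, at a generic point of our divisor, the only multiple root of $W_y$ is one double root of $P_k$. The scheme of roots of $P_k$ is regular. So the corresponding quadratic factor remains irreducible over the strict henselization at that point. Inertia there swaps two roots of $P_k$ and fixes all other roots of $W_y$. The conjugates of these transpositions, for all $k$, generate $(S_e)^d$.

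Any set of more than $d_i$ roots of $W_{i,y}$ contains two roots of the same $P_k$. Swapping them negates the corresponding basis vectors of (4), so (∗) applies. ∎

## 5. Wild stationary phase

This section concerns the wild case. Here Lemma 4(a) fails: each simple zero of $g_0$ produces a wildly ramified cluster, and there are too many of them for Lemma 3.

Put $\phi_g=g^d+\epsilon^d\beta$. Since $\phi_g'=\epsilon^d\beta'$, every good cluster is separable on $B_\eta$.

**Lemma 5.** *Suppose $g_0$ has $s$ good simple zeros and $s+\sum_{y\text{ bad}}w_y\le n$. Then $\mathcal N(\mathcal G)$ is a direct sum of copies of $\mathcal N(\mathcal G_\Sigma)$.*

*Proof.* Adjoin to $\mathbb D$ and $B$ an element $\varpi$ with $\varpi^{d-1}=\epsilon$. This does not change $\Omega$. Fix a good simple zero $y$, and put
$$V=\prod_{y'\text{ bad}}W_{y'}\prod_{\substack{y'\text{ good simple}\\ y'\ne y}}(t-y').$$
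Then $\deg V<n$, and the reduction $V_0$ of $V$ at the closed point satisfies $V_0(y)\ne0$. Taylor expansion gives
$$\phi_{g+\varpi^d\theta V}(z+\varpi^d\tau)-\phi_g(z)=\varpi^{d^2}\,\Theta,$$
where
$$\Theta\equiv\big(g'(z)\tau+V(z)\theta\big)^d+\beta'(z)\tau\pmod\varpi. \tag{6}$$
At this scale, the equation for the roots is additive in $(\theta,\tau)$.

*Step 1: a family of translations.* Let $C$ be the plane curve
$$\big(g_0'(y)c+V_0(y)\theta\big)^d+\beta'(y)c=0$$
in the coordinates $(\theta,c)$. The expression in parentheses identifies $C$ with $\mathbb A^1$, so $C$ is connected.

Let $\mathcal X$ be the henselization of $B\times C$ along the copy of $C$ above the closed point. Let $p_1:\mathcal X\to B$ be the projection. Let $p_2:\mathcal X\to B$ be given by $(\varpi,\,g+\varpi^d\theta V)$. The two maps agree modulo $\varpi$, are essentially smooth along $C$, and contract $C$ to the closed point.

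*Step 2: an isomorphism $p_1^*\mathcal G\cong p_2^*\mathcal G$.* If $y'$ is bad, then $p_1^*W_{y'}$ divides $V$, and hence divides $p_2^*\Phi$. Uniqueness in Hensel's lemma gives $p_1^*W_{y'}=p_2^*W_{y'}$.

If $y'$ is good, let $R_{y'}\to B$ be the scheme of roots $z$ of $W_{y'}$. The scheme $p_1^*R_{y'}$ is henselian along the copy of $C$ on which $z=y'$. On that curve, $\partial\Theta/\partial\tau=\beta'(y')\ne0$. By (6), the equation $\Theta=0$ has the following solution there:
$$\tau=\begin{cases}c&\text{if }y'=y,\\ 0&\text{if $y'\ne y$ is a simple zero of $g_0$},\\ -(V_0(y')\theta)^d/\beta'(y')&\text{if $y'$ is a multiple zero of $g_0$.}\end{cases}$$
This solution lifts uniquely to $p_1^*R_{y'}$. Then $z\mapsto z+\varpi^d\tau$ defines a map $p_1^*R_{y'}\to p_2^*R_{y'}$. Both schemes are finite free over $\mathcal X$, and the map is the identity modulo $\varpi$. So it is an isomorphism. Together these identifications give $p_1^*\mathcal G\cong p_2^*\mathcal G$.

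*Step 3: the fibre $\theta=0$.* The points $(0,c)\in C$ form an additive group $J_y$ of order $d$. Over such a point $p_1=p_2$. There Step 2 gives an automorphism $\gamma_c$ of $R_y$, and the identity on every other cluster.

Uniqueness of the lifts gives $\gamma_c\gamma_{c'}=\gamma_{c+c'}$. For $c\ne0$, the automorphism $\gamma_c$ moves $z$ by $\varpi^d$ times a unit. So $R_y$ is a $J_y$-torsor over $B_\eta$, and the invariant sheaf $\mathcal G_y^{J_y}$ is constant.

*Step 4: only the trivial character contributes.* By smooth base change, the nearby cycles of the duals of $p_1^*\mathcal G$ and $p_2^*\mathcal G$ both restrict on $C$ to the constant complex $\mathcal N(\mathcal G)$. Step 2 therefore gives an automorphism of the constant sheaf $H^*\mathcal N(\mathcal G)$ on $C$.

Since $C$ is connected, this automorphism is the same at every point. At $(0,c)$ it is induced by $\gamma_c$, and at $(0,0)$ it is the identity. Hence $J_y$ acts trivially on $H^*\mathcal N(\mathcal G)$.

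This holds for every good simple zero $y$. Since $\ell\ne p$, we conclude that
$$\mathcal N(\mathcal G)=\mathcal N\Big(\mathcal G_\Sigma\otimes\bigotimes_{y\notin\Sigma}\mathcal G_y^{J_y}\Big).$$
The sheaves $\mathcal G_y^{J_y}$ are constant, which proves the lemma. ∎

**Lemma 6.** *Let $y$ be good with $e=e_y\ge6d$. The Galois group of $W_y$ over $\Omega$ contains the alternating group, and is the symmetric group if $d=2$.*

*Consequently $\mathcal N(\mathcal G_y)$ lies in degrees $\ge1$ if $2\le j_{1,y}\le w_y-2$, or if $d=2$ and $j_{1,y}\ge2$.*

*Proof.* Choose $\lambda$ with $\lambda^{de-1}=\epsilon^d$, and $\alpha$ with $\alpha^d=-\beta(y)$. For indeterminates $c_0,\dots,c_{e-1}$, specialize
$$g=g_0+\alpha\epsilon+\sum_{l<e}c_l\lambda^{e-l}(t-y)^l.$$
This defines a point of $\Omega$ with values in the henselization of the field $\kappa(\bar\eta)(c_0,\dots,c_{e-1})$ for the Gauss valuation. The function $\lambda^{-de}\phi_g(y+\lambda z)$ reduces to
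$$\psi_c(z)=\Big(u_0z^e+\sum_{l<e}c_lz^l\Big)^d+\beta'(y)z,\qquad u_0\ne0.$$
This polynomial is separable of degree $de=w_y$ for every value of $c$. By Hensel's lemma, its Galois group $\Gamma$ over $\overline{\mathbb F}_q(c)$ embeds, as a permutation group, in that of $W_y$.

Any $e$ distinct points are roots of $\psi_c$ for exactly one $c$, by interpolation. So the étale cover of $\mathbb A^e$ parametrizing $e$ distinct ordered roots is irreducible. Thus $\Gamma$ is $e$-transitive.

Let $k$ be a factor of $\psi_0$ of degree $e-1$, and restrict to the pencil $\psi_0+v^dk^d$. Its moving roots solve $\psi_0/k^d=-v^d$. The function $\psi_0/k^d$ has poles of order $d-1$ at the zeros of $k$, and a pole of order $d$ at infinity. Wild inertia at $v=\infty$ therefore supplies a nonidentity element of $\Gamma$ that moves at most $d$ roots. If $d=2$, this is a transposition, and $\Gamma$ is the symmetric group.

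In general, $e$-transitivity gives a conjugate of this element whose support meets the original support in exactly one point. The commutator of the two is a $3$-cycle. Hence $\Gamma$ contains all $3$-cycles.

For the last assertion, apply (∗). Use a transposition inside the chosen set of roots, multiplied if $d>2$ by a transposition outside it. ∎

## 6. The vanishing theorem

**Proposition 7.** *Put $m=\lfloor n/(12d^2)\rfloor$. In both cases of Proposition 1, we have $H^k_c(Y,\mathcal S)=0$ for $k>2n-m$.*

*Proof.* We construct a set $Z$ as in Lemma 2, with $h-c\ge m$ and $Z\subset\{\epsilon=0\}$, such that
$$\mathcal N(\mathcal G)\ \text{ lies in degrees }\ge m\ \text{ at every }x\in Z. \tag{7}$$

This suffices. Consider the exact sequence
$$H_c^{-k}(\overline Y\setminus Z,K)\to H^{-k}(\overline Y,K)\to H^{-k}(Z,K|_Z)$$
for $k>2n-m$. The first term is dual to $H^k(\overline Y\setminus Z,\mathcal F)$, which vanishes by Lemma 2. The last term vanishes because, by (5) and (7), $K|_Z$ lies in degrees $\ge m-2n$. The middle term is dual to $H^k_c(Y,\mathcal S)$.

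Below, $M$ and $R$ are fixed coprime squarefree forms with only good zeros, and $\deg M=m$.

*Separable case.* We may assume $j_1\ge d_1n/d$. Put $h=(d+2)m$ and $\deg R=n-1-h$. Take
$$L=\{[0:Ru]:\deg u=h\},\qquad Z=\rho^{-1}(L)\cap\{M^{d+1}\mid D_1\}.$$
Here $c=(d+1)m$. The degree hypothesis of Lemma 2 holds because $h\le n/(4d)$.

Let $x\in Z$, with $g_0=Ru$. Every zero of $g_0$ in $\Sigma$ is a zero of $u$, so $\sum_{y\in\Sigma}e_y\le2h$. Therefore
$$\sum_{y\in\Sigma}w_y\le2dh+O(1)\le n/2+O(1)\le n.$$
By Lemmas 3 and 4(a), $\mathcal N(\mathcal G)$ is a direct sum of copies of $\bigotimes_{y\in\Sigma}\mathcal N(\mathcal G_y)$. All factors lie in degrees $\ge0$. The $m$ zeros of $M$ belong to $\Sigma$, and their factors lie in degrees $\ge1$ by Lemma 4(b). This proves (7).

*Wild case.* Put $h=5m$ and $\deg R=n-1-6dm-h$. Take
$$L=\{[0:RM^{6d}u]:\deg u=h\}.$$
Define $Z\subset\rho^{-1}(L)$ by $M^2\mid D_1$ and, if $d>2$, also $M^2\mid E_1$. Then $c\le4m$. The forms involved have degree at least $n/2\ge dh+\deg A$, so Lemma 2 applies.

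At $x\in Z$, the form $g_0$ has at most $n-1-6dm$ simple zeros. The bad clusters have total degree at most $5dm+O(1)$. So Lemma 5 applies. Lemma 3 also applies, since $d\ge2$ gives
$$\sum_{y\in\Sigma}w_y\le d(6dm+2h)+O(1)\le11d^2m+O(1)\le n.$$
By Lemma 6, each zero of $M$ contributes a factor in degrees $\ge1$. This proves (7). ∎

The sign system is defined over $\mathbb Z_\ell$. By the universal coefficient sequence and Nakayama's lemma, Proposition 7 also holds with $\mathbb Q_\ell$-coefficients, which we use from now on.

## 7. Betti numbers and the proof of Proposition 1

**Lemma 8.** *We have $\sum_k\dim H^k_c(Y,\mathcal S)\le3(d+4)^{10N}$.*

*Proof.* As in [GWX], we encode squarefreeness by equations of low degree. Take $f$ and the $D_i$ monic. The equations $F_i(f)=D_iE_i$ amount to $N$ equations of degree at most $\max(d,2)$ in $n+N$ unknowns.

For each $i$ with $j_i>0$, add unknown polynomials $u_i,v_i$ of degree less than $j_i$ and $z_i$ of degree less than $2j_i$, subject to
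$$u_iv_iD_i'=1+z_iD_i.$$
This adds $4j_i$ unknowns and $3j_i$ equations of degree at most $3$. By Katz's bound, the resulting variety $\mathcal T$ has total Betti number at most $3(d+4)^{10N}$.

The new equations are solvable exactly when $D_i$ is squarefree and $u_i$ is a unit modulo $D_i$. They then determine $v_i$ and $z_i$. So $\pi:\mathcal T\to Y$ is a torus of rank $J=|\mathbf j|$, with one factor $\mathbb G_m$ for each root of each $D_i$.

The group $H^1_c(\mathbb G_m)$ is one-dimensional and lies in odd degree. Hence $R^J\pi_!\mathbb Q_\ell=\mathcal S$. Squaring on the torus acts on $R^{J+s}\pi_!\mathbb Q_\ell$ by $2^s$, so the Leray spectral sequence degenerates (Lieberman's trick). Therefore $H^k_c(Y,\mathcal S)$ is a direct summand of $H_c^{k+J}(\mathcal T,\mathbb Q_\ell)$. ∎

Combining (3), Proposition 7 and Lemma 8 gives
$$S(\mathbf j)\ll(d+4)^{10dn}\,q^{\,n-n/(24d^2)}.$$
For $q\ge q_0(d)$, the first factor is at most $q^{n/(48d^2)}$. This proves Proposition 1. ∎

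## 8. Proofs of the theorems

The Möbius estimates in Theorems A(ii) and B(i) follow at once from (2) and Proposition 1, since every term has some $j_i=N_i$. From now on the $F_i$ are irreducible.

### The main term

If $|\mathbf j|\le n$, then $f\in\mathcal M_n$ is equidistributed modulo $D_1\cdots D_r$. Hence $S(\mathbf j)=q^nc(\mathbf j)$, where
$$G(\mathbf u)=\sum_{\mathbf j}c(\mathbf j)\mathbf u^{\mathbf j}=\prod_P\frac1{|P|}\sum_{x\bmod P}\ \prod_i\big(1-u_i^{\deg P}\,1_{P\mid F_i(x)}\big).$$
For all but finitely many $P$, the local factor is $1-\sum_i\nu_i(P)(u_i/q)^{\deg P}$, where $\nu_i(P)$ counts the roots of $F_i$ modulo $P$.

Let $\zeta_i$ be the zeta function of the affine curve $F_i=0$. Comparing Euler factors gives
$$G(\mathbf u)=U(\mathbf u)\prod_i\zeta_i(u_i/q)^{-1},$$
where the Euler product $U$ converges absolutely for $|u_i|<q^{1/2}$. By Weil's theorem, $\zeta_i(u/q)^{-1}$ is holomorphic for $|u|<q^{1/2}$ and has a simple zero at $u=1$. Therefore
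$$c(\mathbf j)\ll q^{-|\mathbf j|/3},\qquad\sum_{\mathbf j}c(\mathbf j)=0, \tag{8}$$
and
$$(-1)^r\sum_{\mathbf j}j_1\cdots j_r\,c(\mathbf j)=\lim_{u\to1}\frac{G(u,\dots,u)}{(1-u)^r}=\mathfrak S. \tag{9}$$

For the last equality, use $1-u=\prod_P(1-u^{\deg P}/|P|)$. The logarithm of $(1-u)\zeta_i(u/q)$ is a finite sum of terms $\pm\log(1-\alpha u)$ with $|\alpha|\le1$ and $\alpha\ne1$. Its Taylor series converges at $u=1$, so the Euler product ordered by degree converges to the limit in (9). No factor of $\mathfrak S$ vanishes, since $\nu(P)\le d<q$. Hence $\mathfrak S>0$.

### Proof of Theorems A(i) and B(i)

By (2),
$$\sum_{f\in\mathcal M_n}\prod_i\Lambda(F_i(f))=(-1)^r\sum_{\mathbf j}j_1\cdots j_r\,S(\mathbf j).$$
By (8) and (9), the terms with $j_i<d_in/d$ for all $i$ contribute $\mathfrak Sq^n+O(q^{n-n/(4d)})$. By Proposition 1, the other terms contribute $O(n^{2r}q^{n-n/(48d^2)})$. This proves the asymptotic in Theorem A(i). Theorem B(i) follows in the same way, splitting the sum at $j=n/2$.

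For the unweighted count in Theorem A(i), we discard proper prime powers by fixing the derivative, as in [Poo]. If $F_i(f)$ is a constant times $P^k$ with $k\ge2$, then $P$ divides
$$\operatorname{Res}_X\big(F_i,\ \partial_TF_i+f'\,\partial_XF_i\big).$$
This resultant has degree $O(n)$, and it vanishes for at most one value of $f'$. Each $P$ determines $F_i(f)$, and so allows at most $d$ values of $f$. The derivative $f'$ takes $O(q^{n-n/p})$ values, each $O(q^{n/p})$ times. So only $O(nq^{n-n/p})$ polynomials $f$ are discarded, which is negligible. ∎

### Proof of Theorem B(ii)

If $F(f)$ is not coprime to $\Delta$, it contributes only when it is a constant times a power of a prime dividing $\Delta$. These terms total $O(1)$.

Fix a class $f_0\bmod\Delta$ with $F(f_0)$ coprime to $\Delta$. On this class $F(f)$ is squarefree, because a repeated prime factor would divide $ab'-a'b$. By (1), $\mu(F(f))$ takes a constant value $\sigma\in\{\pm1\}$ on the members of the class in $\mathcal M_n$.

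Let $S^*(j)$ be the sum $S(j)$ restricted to this class. There are three ranges.

* If $n/2\le j\le N-n/2$, apply Proposition 1 to $F(f_0+\Delta X)=a\Delta^dX^d+F(f_0)$, with $n-\deg\Delta$ in place of $n$. It gives $S^*(j)\ll q^{n-n/(48d^2)}$.
* If $j<n/2$, then $S^*(j)=q^n|\Delta|^{-1}c^*(j)$, where $c^*$ is defined by omitting from $G$ the Euler factors at primes dividing $\Delta$. Formulas (8) and (9) hold for $c^*$, with $\mathfrak S$ replaced by
$$\mathfrak S^*=\mathfrak S\prod_{P\mid\Delta}\Big(1-\frac{\nu(P)}{|P|}\Big)^{-1}.$$
* If $j>N-n/2$, passing to complementary divisors gives $S^*(j)=\sigma S^*(N-j)$.

Up to an error $O(q^{(1-\delta)n})$, the class therefore contributes
$$-\frac{q^n}{|\Delta|}\sum_{j\ge0}\big(j+\sigma(N-j)\big)c^*(j)=(1-\sigma)\,\mathfrak S^*\frac{q^n}{|\Delta|}.$$
There are $|\Delta|\prod_{P\mid\Delta}(1-\nu(P)/|P|)$ such classes, and the mean of $\sigma$ over them is $\mathfrak b_n$. Summing over the classes proves the theorem. ∎
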